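\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Grothendieck pairs and cotype]{On Grothendieck pairs\\ and the optimal estimate for their cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gupta, Misra and Ray proved that if $(\cE,F)$ is a Grothendieck pair, then $F$ and $F^*$ have finite cotype. We determine all the spaces $F$ that occur: either $F$ is isomorphic to a Hilbert space, or both $F$ and $F^*$ satisfy Grothendieck's theorem. We show that the $n$-dimensional subspaces of $F$ and $F^*$ have cotype $2$ constant $O(\sqrt{\log\log n})$, so that both spaces have cotype $q$ for every $q>2$. This growth rate is attained. In particular, we construct a Banach space that satisfies Grothendieck's theorem and is not of cotype $2$. As an application, if $F$ has the approximation property, then it is isomorphic to a Hilbert space.
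\end{abstract}
\maketitle

\section{Introduction}

Grothendieck's theorem (G.T.) can be read as a statement about tensor norms. It says that a contraction $A:\ell_\infty^m\to\ell_1^n$ induces a map $\ell_\infty^m\check\otimes\ell_2\to\ell_1^n\hat\otimes\ell_2$ whose norm is bounded by a universal constant. Gupta, Misra and Ray \cite{GMR} asked which spaces can replace $\ell_\infty^n$ and $\ell_2$ here. In this paper all Banach spaces are real and logarithms are to base $2$.

\begin{definition}[\cite{GMR}]
For Banach spaces $E,F$ with $\dim E<\infty$, put
\[K_G(E,F)=\sup\big\{\|A\otimes\id_F\|_{E\check\otimes F\to E^*\hat\otimes F}:\|A\|_{E\to E^*}\le1\big\}.\]
Let $\cE=(E_n)_{n\ge1}$, where $\dim E_n=n$. We call $(\cE,F)$ a Grothendieck pair if, for some $C$,
\[\|A\otimes\id_F\|_{E_m\check\otimes F\to E_n^*\hat\otimes F}\le C\|A\|\qquad\text{for all $m,n$ and all }A:E_m\to E_n^*.\]
\end{definition}

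The main theorem of \cite{GMR} states that $F$ and $F^*$ then have finite cotype. That paper also records a conjecture of Pisier: if moreover $F$ is infinite-dimensional and has the bounded approximation property, then $(\cE,\ell_2)$ is a Grothendieck pair. The recent preprint \cite{OAI} proves that a space with the approximation property (AP) is $K$-convex whenever it and its dual have finite cotype, and deduces this conjecture under AP.

Our first result identifies the spaces $F$, with no approximation hypothesis. Recall that $X$ is a \emph{G.T. space} if every operator from $X$ to a Hilbert space is $1$-summing.

\begin{theorem}\label{class}
A Banach space $F$ belongs to some Grothendieck pair $(\cE,F)$ if and only if
\begin{itemize}
\item[(i)] $F$ is isomorphic to a Hilbert space, or
\item[(ii)] both $F$ and $F^*$ are G.T. spaces.
\end{itemize}
If $(\cE,F)$ is a Grothendieck pair and $\dim F=\infty$, then $(\cE,\ell_2)$ is a Grothendieck pair exactly when \textup{(i)} holds.
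\end{theorem}

Hilbert spaces have cotype $2$, and so do Pisier's examples \cite{P83} of infinite-dimensional spaces satisfying (ii). One might therefore expect cotype $2$ to be the optimal conclusion in the theorem of \cite{GMR}. It is not, and we find the exact loss. Let $C_2(n,X)$ be the supremum of the cotype $2$ constants of the subspaces of $X$ of dimension at most $n$. Our main result is the following.

\begin{theorem}\label{main}
\textup{(i)} If $(\cE,F)$ is a Grothendieck pair, then there is a constant $C$ such that
\[C_2(n,F),\ C_2(n,F^*)\le C\sqrt{\log\log n}\qquad(n\ge4).\]
In particular, $F$ and $F^*$ have cotype $q$ for every $q>2$.

\textup{(ii)} There are a Grothendieck pair $(\cE,F)$ and a constant $c>0$ such that
\[C_2(n,F),\ C_2(n,F^*)\ge c\sqrt{\log\log n}\qquad(n\ge4).\]
\end{theorem}

Part (ii) rests on the next theorem.

\begin{theorem}\label{example}
There is a separable G.T. space $Y$ such that $Y^*$ is a G.T. space of cotype $2$ and $C_2(n,Y)\ge c\sqrt{\log\log n}$ for some $c>0$ and all $n\ge4$. In particular, $Y$ is not of cotype $2$.
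\end{theorem}

Whether every G.T. space has cotype $2$ is an old question; see \cite[Chapter 6]{P86} for the background. So is the same question for the larger class of spaces $X$ with $B(\ell_\infty,X)=\Pi_2(\ell_\infty,X)$, studied in \cite{DPR,Mau}. Theorem \ref{example} answers both in the negative, and we know of no earlier answer. The closest example is Talagrand's symmetric sequence space with the Orlicz property and without cotype $2$ \cite{T94}. That space lies in neither class, because a lattice in the larger class is $2$-concave.

Finally, under AP we strengthen the conclusion of \cite{OAI} on Grothendieck pairs from $K$-convexity to isomorphism with a Hilbert space.

\begin{corollary}\label{AP}
Let $F$ be infinite-dimensional and have AP. Then $(\cE,F)$ is a Grothendieck pair if and only if $F$ is isomorphic to a Hilbert space and $(\cE,\ell_2)$ is a Grothendieck pair.
\end{corollary}

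Section \ref{s2} fixes notation, and Section \ref{s3} contains some lemmas. Theorems \ref{class} and \ref{main}(i) are proved in Section \ref{s4}. As in \cite{GMR}, we start from the trichotomy theorem of \cite{ALPSW}. The cotype estimate uses the sampling and regrouping ideas of Talagrand \cite{T92}, with which Junge \cite{Junge} showed that the Orlicz property implies weak cotype $2$. An iterated logarithm appeared earlier for operators on $\ell_\infty^N$ in \cite{MST}. Section \ref{s5} proves Theorems \ref{example} and \ref{main}(ii). Its main step is a new random construction, which we then combine with the embedding method of Kislyakov and Pisier \cite{P83,P86}. Section \ref{s6} proves Corollary \ref{AP}. None of the proofs depends on \cite{OAI}.

\section{Preliminaries}\label{s2}

We write $|\cdot|$ for Hilbert space norms, $(\eps_i)$ for independent uniform signs, and $g$ for a standard Gaussian vector. The letters $c,C$ denote positive constants that may change from line to line. Standard facts about summing operators can be found in \cite{DJT}, and those from probability in \cite{LT}.

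\subsection{Tensor norms and summing operators}
The projective norm of a tensor, and the nuclear norm of a map between finite-dimensional spaces, are denoted by $\|\cdot\|_\wedge$. As usual, $\pi_p$ is the $p$-summing norm and $\gamma_2$ is the norm of factorization through a Hilbert space. We put
\[f(Z,E)=\inf\{\|\alpha\|\|\beta\|:\ \alpha:Z\to E,\ \beta:E\to Z,\ \beta\alpha=\id_Z\}.\]
For a finite family in $X$, let
\[\|(x_t)\|_w=\sup_{\|\xi\|\le1}\sum_t|\xi(x_t)|=\max_\pm\Big\|\sum_t\pm x_t\Big\|.\]
For a seminorm $q$ on $X$, let $\pi_1(q)$ be the least $C$ with $\sum q(x_t)\le C\|(x_t)\|_w$ for all finite families. This quantity is monotone and subadditive in $q$. If $\zeta$ is a random element of the unit ball of $X^*$, then the seminorm $x\mapsto\E|\zeta(x)|$ has $\pi_1\le1$.

We say that $X$ has the \emph{DPR property} if $\pi_1(v)\le K\pi_2(v)$ for some $K$ and all operators $v$ from $X$ to a Hilbert space. It is equivalent to $B(\ell_\infty,X)=\Pi_2(\ell_\infty,X)$ \cite{DPR}. By a theorem of Maurey \cite[Corollary 11.16]{DJT}, every space of cotype $2$ has this property.

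For $w:\ell_2^d\to X$ put $\ell(w)=\E\|wg\|$. Then $\|w\|\le2\ell(w)$, and $\ell(wU)\le\ell(w)$ for contractions $U$. By \cite{TJ}, there is a contraction $U$ on $\ell_2^d$ with
\begin{equation}\label{few}
\pi_2(w)\le2\Big(\sum_{i\le d}\|wUe_i\|^2\Big)^{1/2}.
\end{equation}

\subsection{Cotype and related notions}
The cotype $q$ constant of $X$ is the least $C$ such that $(\sum\|x_i\|^q)^{1/q}\le C(\E\|\sum\eps_ix_i\|^2)^{1/2}$ for all finite families. The space has the \emph{Orlicz property} with constant $K\ge1$ if $(\sum\|x_t\|^2)^{1/2}\le K\|(x_t)\|_w$ for all finite families.

Hilbert spaces have the Orlicz property, and so do G.T. spaces. To see the latter, take norming functionals $\xi_t$ for the $x_t$ and scalars with $\sum a_t^2=1$, and apply the G.T. property to the contraction $x\mapsto(a_t\xi_t(x))_t$. A space with the Orlicz property does not contain the $\ell_\infty^n$'s uniformly. By the Maurey--Pisier theorem \cite{MP} it then satisfies
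\begin{equation}\label{gauss}
\ell(w)\le C\,\E\Big\|\sum_i\eps_iwe_i\Big\|\qquad\text{for all $d$ and all }w:\ell_2^d\to X.
\end{equation}

Let $\Omega_n=\{-1,1\}^n$ with the uniform measure. On $L_2(\Omega_n;X)$, let $R_n$ be the Rademacher projection, and let $T_t$ multiply the Walsh functions of degree $k$ by $t^k$. For $t\in[-1,1]$, the operator $T_t$ is a contraction.

\begin{theorem}[{\cite[Theorem 20]{ALPSW}}]\label{tri}
There are universal constants $c,C>0$ such that, for $\dim E=n\ge2$ and $1\le A\le\sqrt n$, one of the following holds:
\begin{itemize}
\item[(a)] $f(\ell_\infty^d,E)\le CA\sqrt{\log n}$ for some $d\ge c\sqrt n$;
\item[(b)] $f(\ell_1^d,E)\le CA\sqrt{\log n}$ for some $d\ge c\sqrt n$;
\item[(c)] $f(\ell_2^d,E)\le C\log n$ for some $d\ge cA^2/\log n$.
\end{itemize}
\end{theorem}

\section{Some preparatory lemmas}\label{s3}

The first lemma is essentially contained in \cite[Section 3]{GMR}.

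\begin{lemma}\label{nuc}
The pair $(\cE,F)$ is a Grothendieck pair with constant $C$ if and only if $\|vu\|_\wedge\le C\|u\|\|v\|$ for all $m,n$ and all $u:E_m^*\to F$, $v:F\to E_n$. The constant $K_G(E,F)$ is described in the same way. Moreover,
\[K_G(E,F^*)=K_G(E,F),\qquad K_G(Z,F)\le f(Z,E)^2K_G(E,F).\]
\end{lemma}

\begin{proof}
View $u$ as an element of $E_m\check\otimes F$ and $v$ as an element of $(E_n^*\hat\otimes F)^*$. The pairing of $(A\otimes\id_F)u$ with $v$ is the trace pairing of $A$ with $vu$. Its supremum over $\|A\|\le1$ is $\|vu\|_\wedge$. The equality follows by taking the adjoint of $A\otimes\id_F$. For the inequality, if $\beta\alpha=\id_Z$, write $vu=\beta(\alpha v)(u\alpha^*)\beta^*$.
\end{proof}

\begin{lemma}\label{three}
Let $F$ be a Banach space.
\begin{itemize}
\item[(i)] If $\dim F=\infty$, then $K_G(\ell_2^k,F)\ge\sqrt k/2$.
\item[(ii)] $\sup_kK_G(\ell_\infty^k,F)<\infty$ if and only if $F$ is isomorphic to a Hilbert space. In that case $((\ell_\infty^n),F)$ is a Grothendieck pair.
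\item[(iii)] $\sup_kK_G(\ell_1^k,F)<\infty$ if and only if $F$ and $F^*$ are G.T. spaces. In that case $((\ell_1^n),F)$ is a Grothendieck pair, and $F^{**}$ is also a G.T. space.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By Dvoretzky's theorem there is $u:\ell_2^k\to F$ with $|a|\le\|ua\|\le2|a|$. Extending the coordinates of $u^{-1}$ gives $v:F\to\ell_2^k$ with $vu=\id$ and $\|v\|\le\sqrt k$. Since $\|\id\|_\wedge=k$, the claim follows.

(ii) Let $K$ be the supremum, and let $G\subset F$ be finite-dimensional. For large $k$, choose a contraction $u:\ell_1^k\to G$ whose image of the unit ball contains the ball of radius $1/2$. Choose also a contraction $v:F\to\ell_\infty^k$ with $\|vx\|\ge\|x\|/2$ on $G$. As $\gamma_2(vu)\le\|vu\|_\wedge\le K$, we can write $vu=\alpha\beta$ through a Hilbert space, with $\|\alpha\|\le K$ and $\|\beta\|\le1$. The Hilbertian norm $h(x)=\inf\{|\beta y|:uy=x\}$ on $G$ satisfies $h(x)/2\le\|x\|\le2Kh(x)$. Thus $F$ has type $2$ and cotype $2$, and Kwapie\'n's theorem applies. The converse is G.T.

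(iii) If $u:\ell_\infty^m\to F$ is given by $(x_t)$ and $v:F\to\ell_1^n$, then $\|u\|=\|(x_t)\|_w$ and $\|vu\|_\wedge=\sum_t\|vx_t\|$. So both the finiteness of the supremum and the Grothendieck pair condition say that $\pi_1(v)\le K\|v\|$ for all $n$ and all $v:F\to\ell_1^n$. Since $\ell_2^d$ embeds in $L_1(\Omega_d)$ with distortion $\sqrt2$, this makes $F$ a G.T. space. By Lemma \ref{nuc}, the same is true of $F^*$ and $F^{**}$.

Conversely, let $F$ and $F^*$ be G.T. spaces with constant $K$, and let $v:F\to\ell_1^n$. For every $b:F^*\to\ell_\infty^n$,
\[|\tr(bv^*)|\le\sum_s\|bv^*e_s\|\le\pi_1(b)\|v\|\le K\gamma_2(b)\|v\|\le K\pi_2(b)\|v\|.\]
The norm $\pi_2$ is its own trace dual, so $\gamma_2(v)\le\pi_2(v^*)\le K\|v\|$. Hence $\pi_1(v)\le K^2\|v\|$.
\end{proof}

\begin{lemma}\label{sample}
If $X$ has the Orlicz property with constant $K$, then every $w:\ell_2^d\to X$ satisfies
\[\pi_2(w)\le C_K\big(\ell(w)+d^{1/8}\|w\|\big),\]
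where $C_K$ depends only on $K$.
\end{lemma}

\begin{proof}
Assume $w\ne0$. Take $U$ as in \eqref{few}, and put
\[y_i=wUe_i,\qquad a^2=\sum_i\|y_i\|^2,\qquad p_i=\tfrac12\big(\|y_i\|^2/a^2+1/d\big).\]
Let $Z$ be an independent standard Gaussian scalar times a random vector that equals $y_i/\sqrt{p_i}$ with probability $p_i$. Let $S_k$ be $k^{-1/2}$ times a sum of $k$ independent copies of $Z$. Then $\E\|S_1\|\ge a/2$, and $\E\,\xi(S_k)^2\le\|w\|^2$ whenever $\|\xi\|\le1$.

Let $V_1,\dots,V_r$ be independent copies of $S_k$. The Orlicz property, followed by symmetrization and the contraction principle \cite[Theorem 4.12]{LT}, gives
\[\sqrt r\,\E\|S_k\|\le\E\Big(\sum_l\|V_l\|^2\Big)^{1/2}\le K\,\E\sup_{\|\xi\|\le1}\sum_l|\xi(V_l)|\le Kr\|w\|+4K\,\E\Big\|\sum_lV_l\Big\|.\]
That is, $\E\|S_k\|\le K\sqrt r\|w\|+4K\,\E\|S_{rk}\|$. Take $r=\lceil d^{1/4}\rceil$ and apply this eight times. With $k=r^8\ge d^2$, we get $a\le C_K(d^{1/8}\|w\|+\E\|S_k\|)$.

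Let $k_i$ be the number of times the index $i$ is drawn in $S_k$, and put $\rho_i=k_i/(kp_i)$. Given these numbers, $S_k$ is distributed as $\sum_i\sqrt{\rho_i}\,g_iy_i$. Now $\E\rho_i=1$ and $\sum_i\operatorname{Var}\rho_i\le2d^2/k\le2$, so $\E\max_i\rho_i\le1+\sqrt2$. Hence $\E\|S_k\|\le2\ell(w)$.
\end{proof}

\begin{lemma}\label{threespace}
Let $X$ be a closed subspace of $Y$. If $X$ has the DPR property and $Y/X$ is a G.T. space, then $Y$ has the DPR property.
\end{lemma}

\begin{proof}
Let $K_1,K_2$ be the two constants, and let $v$ map $Y$ to a Hilbert space with $\pi_2(v)\le1$. By Pietsch's theorem there is a random $\zeta$ in the unit ball of $Y^*$ such that $|vx|\le K_1\E|\zeta(x)|$ for $x\in X$. Put $h(y)=(|vy|^2+K_1^2\E\zeta(y)^2)^{1/2}$. For $y\in Y$ and $x\in X$,
\[|vy|\le|v(y-x)|+K_1\E|\zeta(x)|\le K_1\E|\zeta(y)|+\sqrt2\,h(y-x).\]
The function $y\mapsto\inf_{x\in X}h(y-x)$ is a Hilbertian seminorm on $Y/X$, bounded by $(1+K_1^2)^{1/2}$ times the norm. Therefore $\pi_1(v)\le K_1+\sqrt2K_2(1+K_1^2)^{1/2}$.
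\end{proof}

The last two lemmas are due to Pisier \cite{P83,P86}; we include their short proofs. Say that $X$ has \emph{property} (P) with constant $K$ if
\[\Big\|\sum_{i\le n}e_i\otimes x_i\Big\|_{\ell_2^n\hat\otimes X}\le K\,\E\Big\|\sum_{i\le n}\eps_ix_i\Big\|\]
for all finite families. By Khintchine's inequality, $L_1$ has (P) with constant $\sqrt2$.

\begin{lemma}\label{P}
If $X$ has \textup{(P)}, then $X$ is a G.T. space of cotype $2$. If $X^*$ has \textup{(P)} and $X$ has the DPR property, then $X$ is a G.T. space.
\end{lemma}

\begin{proof}
The left side of (P) dominates $(\sum\|x_i\|^2)^{1/2}$. So (P) gives cotype $2$, and hence the DPR property. Let $w:\ell_2^k\to X$, $v:X\to\ell_2^n$ and $h:\ell_2^n\to\ell_2^k$. Applying (P) to $x_i=whe_i$ gives $\tr(vwh)\le K\|v\|\|w\|\|h\|_{\HS}$. Thus $\|vw\|_{\HS}\le K\|v\|\|w\|$. If instead $X^*$ has (P), the same bound follows by taking adjoints. In both cases $\pi_2(v)\le K\|v\|$, and the DPR property finishes the proof.
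\end{proof}

\begin{lemma}\label{lift}
Let $S\subset L_1(\Omega_d)$ be the span of the coordinate functions. There is a universal $\kappa$ such that any $f_1,\dots,f_n\in L_1(\Omega_d)$ admit $f_i'\in f_i+S$ with
\[\E\Big\|\sum\eps_if_i'\Big\|\le\kappa\,\E\operatorname{dist}\Big(\sum\eps_if_i,S\Big).\]
\end{lemma}

\begin{proof}
Choose an odd function $\Phi$ on $\Omega_n$ such that $\Phi(\eps)$ has minimal norm in $\sum\eps_if_i+S$. Then $R_n\Phi=\sum\eps_if_i'$ with $f_i'\in f_i+S$. The function $\Psi=\Phi-R_n\Phi$ is $S$-valued, and its Walsh expansion starts in degree $3$. As $S$ is $\sqrt2$-isomorphic to a Hilbert space, $\|T_{1/2}\Psi\|_2\le\frac{\sqrt2}8\|\Psi\|_2$. From $R_n\Phi=2T_{1/2}\Phi-2T_{1/2}\Psi$ we get
\[\|R_n\Phi\|_2\le2\|\Phi\|_2+\tfrac{\sqrt2}4\big(\|\Phi\|_2+\|R_n\Phi\|_2\big).\]
Thus $\|R_n\Phi\|_2\le4\|\Phi\|_2$. Now apply Kahane's inequality in $L_1(\Omega_d)/S$.
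\end{proof}

\section{Asymptotic behavior of $K_G(E,F)$ and of the cotype constants}\label{s4}

\begin{proposition}\label{dich}
Let $(\cE,F)$ be a Grothendieck pair with $\dim F=\infty$. Then for $p=\infty$ or for $p=1$, we have $\inf_nf(\ell_p^k,E_n)\le3$ for all $k$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{tri} to $E_n$, for large $n$, with $A=(\log n)^3$. In case (c), Lemmas \ref{nuc} and \ref{three}(i) would give $(\log n)^{5/2}\le C(\log n)^2$, which fails for large $n$. So one of (a) and (b) holds for infinitely many $n$.

Suppose it is (a). Then $E_n$ contains $d\ge c\sqrt n$ vectors of norm at least $1$ with $\|(x_i)\|_w\le C(\log n)^4$. We use James's blocking argument. Given $r^2$ vectors of norm at least $1$ with $\|(x_i)\|_w\le\lambda^2$, split them into $r$ groups of size $r$. Either some group has $\|\cdot\|_w\le\lambda$, or each group has a signed sum of norm greater than $\lambda$, and we divide these sums by $\lambda$. In both cases we obtain $r$ vectors of norm at least $1$ with $\|\cdot\|_w\le\lambda$.

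Fix $k\ge2$ and repeat this step $j$ times, where $j$ is maximal with $k^{2^j}\le d$. Since $2^j\ge c\log n/\log k$, we have $(C(\log n)^4)^{2^{-j}}\to1$. So some $E_n$ contains $y_1,\dots,y_k$ of norm at least $1$ with $\|(y_i)\|_w\le3/2$. The triangle inequality gives
\[\tfrac12\max|a_i|\le\Big\|\sum a_iy_i\Big\|\le\tfrac32\max|a_i|.\]
By the injectivity of $\ell_\infty^k$, it follows that $f(\ell_\infty^k,E_n)\le3$. In case (b), apply the same argument to $E_n^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Lemma \ref{three} shows that each of (i) and (ii) is sufficient. Let $(\cE,F)$ be a Grothendieck pair; we may assume $\dim F=\infty$. With $p$ as in Proposition \ref{dich}, Lemma \ref{nuc} gives $\sup_kK_G(\ell_p^k,F)<\infty$. By Lemma \ref{three}, (i) holds if $p=\infty$, and (ii) holds if $p=1$.

If (i) holds, then $\ell_2$ is complemented in $F$, so $(\cE,\ell_2)$ is a Grothendieck pair. Conversely, suppose that $(\cE,\ell_2)$ is a Grothendieck pair. Then $p=1$ is impossible, since it would make $\ell_2$ a G.T. space. So $p=\infty$, and (i) holds.
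\end{proof}

\begin{proposition}\label{upper}
Let $X$ have the Orlicz property. There is a constant $C$ such that, for $n\ge4$, every $w:\ell_2^N\to X$ of rank at most $n$ satisfies
\[\pi_2(w)\le C\sqrt{\log\log n}\ \E\Big\|\sum_i\eps_iwe_i\Big\|.\]
\end{proposition}

\begin{proof}
By \eqref{gauss}, it suffices to bound $P=\pi_2(w)$ by $C\sqrt{\log\log n}\,\ell(w)$. Restricting to the orthogonal complement of the kernel, we may assume $N\le n$. Let $K$ be the Orlicz constant. Put
\[m=\lceil\log\log n\rceil,\qquad D=Bm,\qquad d_j=D^{2^j},\]
where the integer $B\ge2$ will be chosen in terms of $K$. Note that $d_m\ge n$.

By Pietsch's theorem there is a positive operator $A$ with $\|wx\|\le|Ax|$ and $\|A\|_{\HS}\le P$. Order its eigenvalues decreasingly, so that the $k$th is at most $P/\sqrt k$. Let $P_0$ project onto the first $d_0$ eigenvectors. For $1\le j\le m$, let $P_j$ project onto those with index in $(d_{j-1},d_j]$. Put $w_j=wP_j$. Then $\pi_2(w_0)\le2\sqrt D\,\ell(w)$, and $\|w_j\|\le Pd_j^{-1/4}$ for $j\ge1$. Lemma \ref{sample} gives
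\begin{equation}\label{bands}
P\le\sum_{j\ge0}\pi_2(w_j)\le2\sqrt D\,\ell(w)+C_K\sum_{j\ge1}\ell(w_j)+C_KP\sum_{j\ge1}d_j^{-1/8}.
\end{equation}

The vectors $g_j=P_jg$ are independent. Consider the martingale expansion of $\varphi(g_1,\dots,g_m)=\|\sum_{j\ge1}w_jg_j\|$:
\[\varphi=\E\varphi+\sum_{j\ge1}\Delta_j(g_1,\dots,g_j),\qquad\E\varphi\le\ell(w).\]
As a function of $g_j$, the difference $\Delta_j$ has mean zero and is $\|w_j\|$-Lipschitz. Gaussian concentration gives $\E e^{\lambda\Delta_j}\le e^{\lambda^2\|w_j\|^2/2}$. So the maximum of the $2^j$ variables $\Delta_j(\pm g_1,\dots,\pm g_j)$ has expectation at most $2\sqrt j\|w_j\|$. By the Orlicz property,
\[\Big(\sum_{j\ge1}\ell(w_j)^2\Big)^{1/2}\le K\,\E\max_\pm\varphi(\pm g_1,\dots,\pm g_m)\le K\ell(w)+2KP\sum_{j\ge1}\sqrt j\,d_j^{-1/4}.\]
The last sum is at most $CD^{-1/2}$, and the last sum in \eqref{bands} is at most $CD^{-1/4}$. By the Cauchy--Schwarz inequality, \eqref{bands} becomes
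\[P\le\big(2\sqrt B+KC_K\big)\sqrt m\,\ell(w)+CKC_K\big(B^{-1/2}+B^{-1/4}\big)P.\]
Choose $B$ so that the last coefficient of $P$ is at most $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By Theorem \ref{class}, both $F$ and $F^*$ have the Orlicz property. Proposition \ref{upper} gives the estimate, because $(\sum\|we_i\|^2)^{1/2}\le\pi_2(w)$. If $\|x_1\|\ge\|x_2\|\ge\cdots$ is a finite family, the estimate for the first $k$ vectors yields
\[\|x_k\|\le Ck^{-1/2}\sqrt{\log\log(k+3)}\,\Big(\E\Big\|\sum_i\eps_ix_i\Big\|^2\Big)^{1/2}.\]
Summing $q$th powers gives cotype $q$ for every $q>2$.
\end{proof}

\section{A G.T. space without cotype $2$}\label{s5}

We first construct a space with the DPR property whose cotype constants grow like $\sqrt{\log\log n}$. We then embed it in a G.T. space.

\subsection{A random system of vectors}
Put
\[s_j=2^{16^j},\qquad n_j=s_j^6,\qquad J_m=\{2^m+1,\dots,2^{m+1}\},\qquad d_m=\sum_{j\in J_m}n_j,\qquad N_m=d_m^5.\]
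Let the $I_m$ be disjoint sets with $N_m$ elements. We have $s_{j+1}=s_j^{16}$. Also, for large $m$ and all $j\in J_m$, we have $\log N_m\le35\cdot16^{2j}\le s_j$.

\begin{lemma}\label{random}
For all $m\ge m_0$ there are unit vectors $\theta_{ij}\in\ell_2^{n_j}$, for $i\in I_m$ and $j\in J_m$, with the following properties.
\begin{itemize}
\item[(a)] $|\ip{\theta_{ij}}{\theta_{kj}}|\le s_j^{-2}$ for $i\ne k$.
\item[(b)] For each $j$ and each contraction $W$ on $\ell_2^{n_j}$, there is a set $Z\subset I_m$ of at most $2n_j^2$ elements such that
\[\big|\ip{W\theta_{ij}}{\theta_{kj}}-\delta_{ik}\tr W/n_j\big|\le3s_j^{-2}\qquad(i,k\notin Z).\]
\item[(c)] Put $\theta_i=(\theta_{ij})_{j\in J_m}$. For $x=(x_j)_{j\in J_m}$, put $\sigma_m(x)^2=\sum_{j\in J_m}|x_j|^2/n_j$. Then
\[\frac1{N_m}\sum_{i\in I_m}\ip{\theta_i}x^2\le2\sigma_m(x)^2,\qquad\frac1{N_m}\sum_{i\in I_m}|\ip{\theta_i}x|\ge\frac{\sigma_m(x)}6.\]
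\end{itemize}
\end{lemma}

\begin{proof}
Choose the $\theta_{ij}$ independently and uniformly from $\{\pm n_j^{-1/2}\}^{n_j}$. Fix $j$, and write $s,n,N$ for $s_j,n_j,N_m$. Given a contraction $W$, call an ordered pair $(i,k)$, possibly with $i=k$, \emph{bad} if the left side in (b) exceeds $s^{-2}$. This has probability at most $2e^{-cns^{-4}}=2e^{-cs^2}$. For $i\ne k$ this is Hoeffding's inequality, and for $i=k$ it is the Hanson--Wright inequality \cite{RV}, since $\|W\|_{\HS}^2\le n$. Taking $W=\id$, we see that (a) fails with probability at most $2N^2e^{-cs^2}\le e^{-s}$.

Take an $s^{-2}$-net of the contractions, in operator norm, with at most $(3s^2)^{n^2}$ elements. Pairs that involve disjoint sets of indices are bad independently. So the probability that some $W$ in the net has $n^2$ disjoint bad pairs is at most
\[\big(3s^2\cdot N^2\cdot2e^{-cs^2}\big)^{n^2}\le e^{-s}.\]
Outside this event, for $W$ in the net, let $Z$ consist of the indices in a maximal disjoint family of bad pairs. No bad pair avoids $Z$. Passing from the net to an arbitrary $W$ costs $2s^{-2}$, and (b) follows.

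For (c), write $d=d_m$ and $\ip{\theta_i}x=\ip{\omega_i}y$, where $y=(x_j/\sqrt{n_j})_j$ and the $\omega_i$ are independent and uniform on $\Omega_d$. By Hoeffding's inequality, outside an event of probability $2d^4e^{-d/8}$, every Walsh function of degree $1$ to $4$ has empirical mean at most $1/(2d^2)$ in absolute value. Let $|y|=1$, so that $\|y\|_1^4\le d^2$. Expanding powers, we see that the empirical second and fourth moments of $\ip{\omega_i}y$ are within $1/2$ of their expectations. So the second moment lies in $[1/2,3/2]$ and the fourth is at most $4$. By H\"older's inequality, the first absolute moment is at least $2^{-3/2}/2>1/6$.

For large $m$, the sum of all the failure probabilities is less than $1$.
\end{proof}

\subsection{The space $X$}
From now on $m\ge m_0$, and arrays $b=(b_{ij})$ are indexed by $\bigcup_mI_m\times J_m$. Let $\cB$ be the set of finitely supported arrays such that
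\[\sum_i\max_jb_{ij}^2\le1\qquad\text{and}\qquad\#\{i:b_{ij}\ne0\}\le s_j\ \text{ for each }j.\]
An array stays in $\cB$ if some of its entries are replaced by zero. Put $\xi_b=(\sum_ib_{ij}\theta_{ij})_j\in\bigoplus_j\ell_2^{n_j}$. By Lemma \ref{random}(a),
\begin{equation}\label{rip}
\Big|\sum_ib_{ij}\theta_{ij}\Big|^2\le2\sum_ib_{ij}^2\qquad(b\in\cB).
\end{equation}
Let $X$ be the completion of the algebraic direct sum $\bigoplus_j\ell_2^{n_j}$ under the norm
\[\|x\|=\max\Big\{\Big(\sum_j|x_j|^2\Big)^{1/2},\ \sup_{b\in\cB}\ip{\xi_b}x\Big\}.\]
The first term in the maximum is denoted by $|x|$.

\begin{proposition}\label{lower}
$C_2(n,X)\ge c\sqrt{\log\log n}$ for all $n\ge4$.
\end{proposition}

\begin{proof}
For $i\in I_m$, the vector $\theta_i$ is of the form $\xi_b$ with $b\in\cB$. Hence $\|\theta_i\|\ge\ip{\theta_i}{\theta_i}=2^m$. Let $\Gamma=N_m^{-1/2}\sum_{i\in I_m}\eps_i\theta_i$, so that $\E|\Gamma|^2=2^m$. By Lemma \ref{random}(c), each $\ip{\theta_{kj}}{\Gamma_j}$ is a Rademacher sum of variance at most $2/n_j$. Therefore
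\[\E\max_{k\in I_m}\ip{\theta_{kj}}{\Gamma_j}^2\le C\log N_m/n_j\le Cs_j/n_j.\]
Since $\sum_k|b_{kj}|\le\sqrt{s_j}$ for $b\in\cB$, we obtain
\[\Big(\E\sup_{b\in\cB}\ip{\xi_b}\Gamma^2\Big)^{1/2}\le C\sum_{j\in J_m}\frac{s_j}{\sqrt{n_j}}\le C.\]
Thus $(\E\|\Gamma\|^2)^{1/2}\le C2^{m/2}$, while the $\ell_2$-sum of the norms of the terms of $\Gamma$ is at least $2^m$. These terms lie in a space of dimension $d_m$, so $C_2(d_m,X)\ge c2^{m/2}$. To conclude, note that $\log\log d_{m+1}\le C2^m$.
\end{proof}

Fix $M$. Let $X_M\subset X$ be the sum of the blocks with $j\in J_m$, $m\le M$, and let $\cB_M$ be the corresponding part of $\cB$. No constant below depends on $M$. The key point is that, when $b$ is random and all its entries are small in mean square, $\xi_b$ has an essentially scalar covariance on each block. Let $\|\cdot\|_{\tr}$ denote the trace norm.

\begin{lemma}\label{cov}
Let $b$ be a random element of $\cB_M$ with $\E b_{ij}^2\le1/s_{j+1}$ for all $i,j$. Put $\rho_j=\sum_i\E b_{ij}^2$ and $\Sigma=\E\,\xi_b\otimes\xi_b$. Then
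\[\Big\|\Sigma-\bigoplus_j\frac{\rho_j}{n_j}\id_{\ell_2^{n_j}}\Big\|_{\tr}\le C.\]
\end{lemma}

\begin{proof}
Write $\xi_b=(\xi_j)_j$ and $\Sigma=(\Sigma_{jk})$. Fix $j$, and put $s=s_j$, $n=n_j$ and $\beta=(b_{ij})_i$. Given a contraction $W$, take $Z$ from Lemma \ref{random}(b). The left side in (b) never exceeds $2$. Also $\beta$ has at most $s$ nonzero entries, and $|\beta|\le1$. Hence
\[\big|\ip{W\xi_j}{\xi_j}-|\beta|^2\tr W/n\big|\le3s^{-2}\|\beta\|_1^2+4\|\beta\|_1\|1_Z\beta\|_1\le3/s+4s\,|1_Z\beta|.\]
The set $Z$ does not depend on $b$, so $\E|1_Z\beta|^2\le2n^2/s^{16}=2s^{-4}$. Taking expectations, and then the supremum over $W$, we get
\[\|\Sigma_{jj}-\rho_jn_j^{-1}\id\|_{\tr}\le9/s_j.\]
In particular, $\|\Sigma_{jj}\|\le10/s_j$.

Now let $j<k$. Applying the Cauchy--Schwarz inequality to each coordinate of $\xi_j$, and using \eqref{rip}, we find $\|\Sigma_{jk}\|_{\HS}^2\le\E|\xi_j|^2\,\|\Sigma_{kk}\|\le20/s_k$. The rank of $\Sigma_{jk}$ is at most $n_j$, and $s_k\ge s_j^{16}$. So
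\[\|\Sigma_{jk}\|_{\tr}\le5s_j^3s_k^{-1/2}\le5s_j^{-1}s_k^{-1/4}.\]
The bounds for the diagonal and the off-diagonal blocks are summable.
\end{proof}

\begin{proposition}\label{DPR}
The space $X$ has the DPR property.
\end{proposition}

\begin{proof}
By density, it suffices to prove this for the spaces $X_M$ with a uniform constant. For a random functional $\xi$, put $q_\xi(x)=(\E\ip\xi x^2)^{1/2}$. We use Maurey's theorem for the cotype $2$ spaces $\ell_2$ and $\ell_2(\ell_1)$, in the following form.
\begin{itemize}
\item[($*$)] If $V$ is a contraction from $X_M$ into one of these spaces, and $\beta$ is a random functional on that space with $\E\|\beta\|^2\le1$, then $\pi_1(q_{V^*\beta})\le C$.
\end{itemize}
Indeed, the map that sends $y$ to $\beta(y)\in L_2$ has $2$-summing norm at most $1$. In particular, since $|x|\le\|x\|$,
\begin{equation}\label{euclid}
\pi_1(q_\eta)\le C(\E|\eta|^2)^{1/2}\qquad\text{for every random vector }\eta.
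\end{equation}

Let $v$ map $X_M$ to a Hilbert space with $\pi_2(v)\le1$. The norm of $X_M$ is a supremum over two compact sets of functionals. Pietsch's theorem therefore gives a random $\eta$ with $|\eta|\le1$ and a random $b\in\cB_M$ such that $|vx|\le q_\eta(x)+q_{\xi_b}(x)$. By \eqref{euclid}, it remains to bound $\pi_1(q_{\xi_b})$.

Put $\lambda_i=\E\max_jb_{ij}^2$, so that $\sum_i\lambda_i\le1$. Write $b=b'+b''+b'''$, where the three arrays keep the entries $(i,j)$ with, respectively,
\[\lambda_i>1/s_j,\qquad1/s_{j+1}<\lambda_i\le1/s_j,\qquad\lambda_i\le1/s_{j+1}.\]
We estimate the three corresponding seminorms separately.

\emph{The array $b'$.} The set $A_j=\{i:\lambda_i>1/s_j\}$ is not random and has at most $s_j$ elements. Define
\[V:X_M\to\ell_2(\ell_1),\qquad Vx=\big(1_{A_j}(i)\ip{\theta_{ij}}{x_j}\big)_{i,j},\]
where the outer index is $i$. Every array in the unit ball of $\ell_2(\ell_\infty)$ that is supported on $\{(i,j):i\in A_j\}$ belongs to $\cB$. So $V$ is a contraction. As $\xi_{b'}=V^*b$, statement ($*$) gives $\pi_1(q_{\xi_{b'}})\le C$.

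\emph{The array $b''$.} For each $i$, at most one $j$ is kept. By \eqref{rip}, $|\xi_{b''}|^2\le2\sum_i\max_jb_{ij}^2\le2$. So \eqref{euclid} applies.

\emph{The array $b'''$.} This array satisfies the hypothesis of Lemma \ref{cov}. Put $\tau_m=\sum_{i\in I_m}\lambda_i$. Then $\sum\tau_m\le1$, and $\rho_j\le\tau_m$ for $j\in J_m$. Let $\Delta$ be the symmetric operator whose trace norm is bounded in Lemma \ref{cov}, and let $\eta'$ be a centered Gaussian vector with covariance $(\Delta^2)^{1/2}$. Then $\E|\eta'|^2\le C$, and
\[q_{\xi_{b'''}}(x)\le\sigma(x)+q_{\eta'}(x),\qquad\text{where}\quad\sigma(x)^2=\sum_m\tau_m\sigma_m(x)^2.\]
The second term is handled by \eqref{euclid}. For the first, choose $i_m$ uniformly from $I_m$ and signs $\eps_m$, all independently, and put $\zeta=\sum_m\eps_m\sqrt{\tau_m}\,\theta_{i_m}$. This functional always has the form $\xi_a$ with $a\in\cB_M$, so it lies in the dual unit ball. The inequalities of Khintchine and Jensen, together with Lemma \ref{random}(c), give
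\[\E|\ip\zeta x|\ge\frac1{\sqrt2}\Big(\sum_m\tau_m\big(\E|\ip{\theta_{i_m}}x|\big)^2\Big)^{1/2}\ge\frac{\sigma(x)}{6\sqrt2}.\]
Hence $\pi_1(\sigma)\le6\sqrt2$, which completes the proof.
\end{proof}

\subsection{Embedding in a G.T. space}
The construction below is that of \cite{P83}. We need in addition to control the quotient.

\begin{proposition}\label{embed}
Every separable Banach space $X$ embeds isometrically in a separable Banach space $Y$ such that both $Y^*$ and $Y/X$ have property \textup{(P)}.
\end{proposition}

\begin{proof}
Let $\kappa\ge1$ be as in Lemma \ref{lift}. Put $\delta=(2\sqrt2(1+\kappa))^{-1}$ and $K=2\sqrt2\kappa$. Define $r_d:\ell_2^d\to L_1(\Omega_d)$ by $r_da=\sum a_i\eps_i$, so that $|a|\le\sqrt2\|r_da\|$. Set $Y_0=X$. Given $Y_k$ and an operator $u_k:\ell_2^d\to Y_k$ with $\|u_k\|\le\delta$, where $d=d(k)$, let
\[Y_{k+1}=\big(Y_k\oplus_1L_1(\Omega_d)\big)\big/\{(u_ka,-r_da):a\in\ell_2^d\}.\]
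Since $\|u_ka\|\le\|r_da\|$, the natural map $Y_k\to Y_{k+1}$ is an isometry. The natural map $\iota:L_1(\Omega_d)\to Y_{k+1}$ is a contraction with $\iota r_d=u_k$. Let $Y$ be the completion of $\bigcup Y_k$. Each $Y_k$ is separable, so by a diagonal enumeration we can arrange that, for every $d$, the $u_k$ with $d(k)=d$ are dense in the ball of radius $\delta$ of $B(\ell_2^d,Y)$.

\emph{The dual.} For $\omega\in\Omega_d$, put $\Phi(\omega)=\iota(2^d1_{\{\omega\}})$. Then $\|\Phi(\omega)\|\le1$ and $u_ke_i=\E\,\eps_i\Phi(\eps)$. Hence, for $\xi_1,\dots,\xi_d\in Y^*$,
\[\sum_i\xi_i(u_ke_i)\le\E\Big\|\sum_i\eps_i\xi_i\Big\|.\]
Since $\ell_2^d\hat\otimes Y^*=B(\ell_2^d,Y)^*$, the space $Y^*$ has (P) with constant $1/\delta$.

\emph{The quotient.} The finite-dimensional spaces $Q_k=Y_k/X$ increase and have dense union in $Y/X$. We show by induction that each has (P) with constant $K$. This is trivial for $Q_0=\{0\}$. Let $\bar u:\ell_2^d\to Q_k$ be induced by $u_k$. Then
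\[Q_{k+1}=\big(Q_k\oplus_1L_1(\Omega_d)\big)\big/\{(\bar ua,-r_da):a\in\ell_2^d\}.\]
Let $z_1,\dots,z_n\in Q_{k+1}$. For each $\eps$, choose a representative $(y(\eps),f(\eps))$ of $\sum\eps_iz_i$ of minimal norm. Put $\alpha=\E\|y(\eps)\|$ and $\beta=\E\|f(\eps)\|$, so that $\alpha+\beta=\E\|\sum\eps_iz_i\|$.

By Lemma \ref{lift}, we can choose representatives $(y_i,f_i)$ of the $z_i$ with $\E\|\sum\eps_if_i\|\le\kappa\beta$. For each $\eps$ there is $a(\eps)$ such that
\[\sum\eps_iy_i-y(\eps)=\bar ua(\eps),\qquad f(\eps)-\sum\eps_if_i=r_da(\eps).\]
Therefore $\E\|\sum\eps_iy_i\|\le\alpha+\sqrt2\,\delta(1+\kappa)\beta=\alpha+\beta/2$. Using (P) in $Q_k$ and in $L_1$, we conclude that
\[\Big\|\sum e_i\otimes z_i\Big\|_\wedge\le\Big\|\sum e_i\otimes y_i\Big\|_\wedge+\Big\|\sum e_i\otimes f_i\Big\|_\wedge\le K(\alpha+\beta/2)+\sqrt2\kappa\beta=K(\alpha+\beta).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
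Apply Proposition \ref{embed} to the space $X$ constructed above. By Lemma \ref{P}, both $Y^*$ and $Y/X$ are G.T. spaces of cotype $2$. Proposition \ref{DPR} and Lemma \ref{threespace} show that $Y$ has the DPR property. So $Y$ is a G.T. space, by the second part of Lemma \ref{P}. Since $Y\supset X$, Proposition \ref{lower} gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $F=Y\oplus Y^*$, with $Y$ as in Theorem \ref{example}. By Lemma \ref{three}(iii), $Y^{**}$ is a G.T. space. Hence so are $F$ and $F^*\cong Y^*\oplus Y^{**}$, and $((\ell_1^n),F)$ is a Grothendieck pair. Both $F$ and $F^*$ contain a copy of $Y$.
\end{proof}

\section{An application to the approximation property}\label{s6}

The next proposition is a special case of the main theorem of \cite{OAI}. Under the bounded approximation property it also follows from \cite{P81}. Our cotype estimate allows a short direct proof, modeled on Pisier's logarithmic bound for the $K$-convexity constant and on his factorization theorem \cite[Chapters 3 and 4]{P86}.

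\begin{proposition}\label{Kconv}
If $F$ has AP and both $F$ and $F^*$ have the Orlicz property, then $F$ does not contain the $\ell_1^k$'s uniformly.
\end{proposition}

\begin{proof}
For $n\ge2$, let $\cZ_n\subset F^*\otimes F$ consist of the tensors
\[z=\E[\Psi\otimes R_n\Phi]=\sum_{i\le n}\E[\eps_i\Psi]\otimes\E[\eps_i\Phi],\]
where $\Psi$ and $\Phi$ lie in the unit balls of $L_2(\Omega_n;F^*)$ and $L_2(\Omega_n;F)$. This set is balanced. By Bessel's inequality, its elements have operator norm at most $1$.

Let $N=2^n$, and let $A$ be a contraction on $\ell_2^N$. Proposition \ref{upper} gives, in both $F$ and $F^*$,
\[\Big(\sum_t\Big\|\sum_sA_{st}y_s\Big\|^2\Big)^{1/2}\le C\sqrt n\,\Big(\E\Big\|\sum_s\eps_sy_s\Big\|^2\Big)^{1/2}.\]
By duality, the following holds in both spaces. If $\sum_t\|\phi_t\|^2\le1$, then the vectors $\sum_tA_{st}\phi_t$, $s\le N$, are the Rademacher coefficients of a function on $\Omega_N$ of $L_2$ norm at most $C\sqrt n$. Now regard $A$ as acting on $L_2(\Omega_n)$. Apply this statement to $\phi_t=N^{-1/2}\Phi(t)$ with the matrix $A$, and to $N^{-1/2}\Psi(s)$ with the identity matrix. We obtain
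\begin{equation}\label{rem}
\E[\Psi\otimes A\Phi]\in Cn\,\cZ_{2^n}.
\end{equation}

Let $l\ge1$ be an integer. By Bernstein's inequality and the Hahn--Banach theorem, there is a signed measure $\nu$ on $[-1/2,1/2]$, of total variation at most $2l$, such that $\int p\,d\nu=p'(0)$ for all polynomials of degree at most $l$. Comparing Walsh multipliers gives
\[R_n=\int T_t\,d\nu(t)+l2^{-l}A,\]
where $A$ is a contraction on scalar $L_2(\Omega_n)$. By \eqref{rem}, every $z\in\cZ_n$ is therefore the sum of a tensor of projective norm at most $2l$ and an element of $Cnl2^{-l}\cZ_{2^n}$. Choose $l\le B\log n$ with $Cnl2^{-l}\le1/(2n)$, where $B$ does not depend on $n$. Then the set $\mathcal W=\bigcup_{n\ge2}\cZ_n/\log n$ satisfies
\[\mathcal W\subset\{z:\|z\|_\wedge\le2B\}+\tfrac12\mathcal W.\]

Iterate this inclusion. The remainders tend to zero in operator norm. So each $z\in\mathcal W$ defines the same operator as an element of $F^*\hat\otimes F$ of norm at most $4B$. Since $F$ has AP, the map $F^*\hat\otimes F\to B(F,F)$ is injective. Thus $|\tr z|\le4B$. This means that $\|R_n\|\le4B\log n$ on $L_2(\Omega_n;F)$.

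On the other hand, $\|R_n\|\ge\sqrt{n/2}$ on $L_2(\Omega_n;L_1(\Omega_n))$, as the function $\prod_i(1+\eps_i\eps_i')$ shows. So $F$ cannot contain the $\ell_1^k$'s uniformly.
\end{proof}

\begin{proof}[Proof of Corollary \ref{AP}]
The condition is clearly sufficient. For necessity, by Theorem \ref{class} we only have to exclude that $F$ and $F^*$ are both G.T. spaces. If they are, then Proposition \ref{Kconv} applies. By Pisier's theorem \cite{P82}, an infinite-dimensional space that does not contain the $\ell_1^k$'s uniformly contains uniformly complemented copies of the $\ell_2^k$'s. This is impossible in a G.T. space, since $\pi_1(\id_{\ell_2^k})\ge\sqrt k$.
\end{proof}

The approximation hypothesis cannot be dropped, either from Corollary \ref{AP} or from Pisier's conjecture. Indeed, let $F$ be the space of Theorem \ref{example}, or one of Pisier's spaces from \cite{P83}. By Lemma \ref{three}(iii), $((\ell_1^n),F)$ is a Grothendieck pair, while $((\ell_1^n),\ell_2)$ is not.

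\end{document}
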